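\documentclass[12pt,reqno,tbtags]{amsart}
\usepackage{amsmath,amsfonts,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{On the Power of Two Needed for Cocyclic Hadamard Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cocyclic Hadamard conjecture asks for a cocyclic Hadamard matrix of order $4k$ for every $k$. The known general theorems give order $2^tk$ when $t\geq a+b\log_2k$, with $b=4/5$ at best, and de Launey showed that any $b>0$ will do for a set of $k$ of positive density. We show that, for every $k$, it is enough that $t\geq c^{\log^*k}$, where $c$ is an absolute constant and $\log^*$ is the iterated logarithm. Thus $t$ may be taken to grow more slowly than any fixed iterate of the logarithm. We also show that every cohomology class of every finite group $G$ is the restriction of the class of a cocyclic Hadamard matrix indexed by $G\times\Z_2^t$, with $t=O(\log|G|)$. The proof builds small complete complementary codes of every length from sums of smooth numbers, and carries them into an extraspecial group by means of bent functions.
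\end{abstract}

\keywords{Hadamard matrices, asymptotic existence, cocyclic Hadamard matrices, relative difference sets, Hadamard groups, complementary sequences, smooth numbers.}

\maketitle

\section{Overview}

A \emph{cocycle} on a group $G$ is a map $\psi:G\times G\to\{\pm1\}$ such that $\psi(1,1)=1$ and
\begin{equation}\label{CocycleEqn}
\psi(g,h)\psi(gh,l)=\psi(h,l)\psi(g,hl)\qquad(g,h,l\in G).
\end{equation}
When $G$ is finite and $[\psi(g,h)]$ is a Hadamard matrix, $\psi$ is called \emph{orthogonal}, and the matrix is a \emph{cocyclic Hadamard matrix indexed by $G$}. Such matrices are equivalent to relative $(|G|,2,|G|,|G|/2)$-difference sets in central extensions of $G$, and to Ito's Hadamard groups \cite{DeFlHo00,Flan97}. De Launey and Horadam \cite{DeHo93} conjectured that there is one of every order $4k$.

Following the asymptotic existence theorems of Seberry \cite{Sebe76} and Craigen \cite{Crai95} for ordinary Hadamard matrices, de Launey and Smith \cite{DeSm01} obtained cocyclic Hadamard matrices of order $2^tk$, for odd $k>1$, whenever $t\geq[8\log_2k]$. De Launey and Kharaghani \cite{DeKh09} lowered this to $t\geq10+8[\frac1{10}\log_2(k-1)]$, which is the best bound we know of that holds for all $k$. De Launey \cite{DeLa09} showed that, for each $\epsilon>0$, some $t\leq2+\epsilon\log_2k$ works for a positive proportion of all $k$.

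Let $\log^*x$ be the number of times the natural logarithm must be applied to $x$ to reach a number which is at most $1$. Our main result is the following.

\begin{theorem}\label{MainThm}
There is an absolute constant $c_1$ such that, for all integers $k\geq2$ and $t\geq c_1^{\log^*k}$, there is a cocyclic Hadamard matrix of order $2^tk$ indexed by $\Z_k\times\Z_2^t$.
\end{theorem}

The cyclic group can be replaced by any finite group, and the cohomology class on that group can be prescribed.

\begin{theorem}\label{GroupThm}
There is an absolute constant $c_2$ with the following property. Let $\psi$ be a cocycle on a non-trivial finite group $G$. Suppose that either
\begin{enumerate}[\rm(i)]
\item $G$ has a subnormal series with $r$ factors, all cyclic, and $t\geq r\,c_2^{\log^*|G|}$, or
\item $G$ is arbitrary, and $t\geq c_2\log|G|$.
\end{enumerate}
Then there is an orthogonal cocycle on $G\times\Z_2^t$ whose restriction to $G$ is cohomologous to $\psi$.
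\end{theorem}

For example, (i) applies with $r\leq2$ to every group of squarefree order. By (ii), every finite group is a direct factor of a Hadamard group whose order is bounded by a fixed power of its own.

We deduce both theorems from a result about matrices of sequences. Given a cocycle $\psi$ on $G$, let $\Z_\psi G$ be the ring with $\Z$-basis $u_g$ $(g\in G)$, multiplication $u_gu_h=\psi(g,h)u_{gh}$, and involution $u_g^*=u_g^{-1}$. For a matrix $U$ over this ring, $U^*$ is obtained by transposing and applying the involution to each entry. Let $S$ be a finite subset of $G$. We say that a square matrix $U$ of order $N$ is \emph{flat on $S$} if each entry has the form $\sum_{g\in S}\pm u_g$, and
\[
UU^*=N|S|\,I.
\]
When the ring is $\Z[z,z^{-1}]$ and $S=\{1,z,\dots,z^{L-1}\}$, we call $U$ a \emph{flat matrix of length $L$}. This is the same thing as a binary complete complementary code. A flat matrix of length $1$ is a Hadamard matrix.

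\begin{theorem}\label{FlatThm}
There is an absolute constant $c_3$ such that, for all integers $L\geq2$ and $n\geq c_3^{\log^*L}$, there is a flat matrix of length $L$ and order $2^n$.
\end{theorem}

A flat matrix has no symmetry acting transitively on its rows. The next lemma supplies one, at the cost of multiplying $n$ by four.

\begin{lemma}\label{LiftLemma}
Let $\psi$ be a cocycle on a finite group $G$. If some matrix of order $2^n$ over $\Z_\psi G$ is flat on $G$, then, for all $t\geq4n$, there is an orthogonal cocycle on $G\times\Z_2^t$ whose restriction to $G$ is cohomologous to $\psi$.
\end{lemma}

Replacing $z$ by a generator of $\Z_k$ turns a flat matrix of length $k$ into a matrix which is flat on $\Z_k$. So Theorem~\ref{FlatThm} and Lemma~\ref{LiftLemma} together imply Theorem~\ref{MainThm}.

\begin{remark}
1. By Theorem~\ref{MainThm}, if $t\geq c_1^{\log^*x}$, then every multiple of $2^t$ up to $x$ is the order of a cocyclic Hadamard matrix. So, for large $x$, the number of such orders up to $x$ exceeds $x/\log\cdots\log x$, with any fixed number of logarithms. The count of de Launey and Gordon \cite{DeGo10}, from products of Paley matrices, is $x/(\log x)^{1+o(1)}$.\newline
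2. More has been known when the cocyclic condition is dropped. Du and Jiang \cite{DuJi24} reached $t=\frac3{20}\log_2k+O(1)$. Sparse sums of Golay lengths give $t=o(\log k)$; see Young \cite{Youn26}, who refers to Mark \cite{Mark26}. According to \cite{Skew26}, Kolpakov has claimed $t\leq2^{O(3^{\log^*k})}$ for symmetric Hadamard matrices. We have seen only the statement of that result, and its proof may overlap with Section~\ref{FlatSection}. Our bound has one exponential fewer. The main point, however, is that our matrices are cocyclic, and that the cost of making them so is only a constant factor in $t$.
\end{remark}

These results fall short of the conjecture. We do not obtain a bounded $t$, we obtain no new orders congruent to $4$ modulo $8$, and we have not computed the constants. In fact the constructions of Section~\ref{FlatSection} cannot give a bounded $t$. To see this, call a set of positive integers \emph{thin} if $\sum L^{-\sigma}$, taken over the set, converges for all $\sigma>0$. The sum of two thin sets is thin, since $(a+b)^2\geq ab$. The multiplicative semigroup generated by a thin set is thin, by comparison with an Euler product. We form new lengths only by multiplying and by adding, and each addition increases the order of the matrix. So the lengths we reach with any bounded order form a thin set.

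Our cocycles come from extraspecial groups, as in \cite{DeKh09,DeSm01}. Some non-commutativity is unavoidable: with an abelian extension group, $t$ cannot always be smaller than a multiple of $\log k$.

\begin{proposition}\label{Proposition}
Let $k=p^2$, where $p\equiv3\pmod4$ is prime. If $\Z_k\times\Z_2^t$ has an orthogonal cocycle $\psi$ such that $\psi(g,h)=\psi(h,g)$ for all $g$ and $h$, then $t\geq\frac12\log_2k-1$.
\end{proposition}

Section~\ref{FlatSection} contains the proof of Theorem~\ref{FlatThm}. Section~\ref{GroupSection} derives Theorem~\ref{GroupThm} from it, taking Lemma~\ref{LiftLemma} for granted. Proposition~\ref{Proposition} is proved in Section~\ref{PropositionSection}, and Lemma~\ref{LiftLemma} in Section~\ref{LemmaSection}.

\section{Proof of Theorem 1.3}\label{FlatSection}

Let $\tau(L)$ be the least $n\geq0$ for which there is a flat matrix of length $L$ and order $2^n$. Thus $\tau(1)=0$. Taking Kronecker products with the Hadamard matrix $H_2$ of order $2$, we get a flat matrix of length $L$ and order $2^n$ for every $n\geq\tau(L)$. Put
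\[
T(x)=\max\{1,\tau(1),\tau(2),\dots,\tau([x])\}
\qquad\mbox{and}\qquad
Q(x)=\exp\bigl((\log\log x)^2\bigr).
\]

\begin{lemma}\label{RecursionLemma}
$T(x)$ is finite for all $x\geq1$, and there is an absolute constant $c_4\geq1$ such that $T(x)\leq c_4T(Q(x))$ for all sufficiently large $x$.
\end{lemma}

Let us first check that this gives Theorem~\ref{FlatThm}. For large $x$,
\[
Q(Q(x))=\exp\bigl(4(\log\log\log x)^2\bigr)\leq\log x.
\]
So there is an $x_1$ such that $T(x)\leq c_4^2\,T(\log x)$ for all $x\geq x_1$. By iteration, $T(x)\leq T(x_1)c_4^{2\log^*x}$. Since $\log^*L\geq1$ for $L\geq2$, the theorem holds with $c_3=T(x_1)c_4^2$.

To prove Lemma~\ref{RecursionLemma} we need one rule for multiplying lengths and one for adding them. We state the ingredients of the first for an arbitrary ring $\Z_\psi G$, since we use them again in Section~\ref{GroupSection}. A \emph{selector on $S$} is a square matrix $R=\sum_{g\in S}R_gu_g$ such that $RR^*=|S|I$, and such that each $R_g$ is a $(0,\pm1)$-matrix with exactly one non-zero entry in each column. We say that a product $SS'$ of subsets of $G$ is \emph{exact} if $|SS'|=|S||S'|$.

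\begin{lemma}\label{SelectorLemma}
\begin{enumerate}[\rm(a)]
\item A direct sum of selectors on $S$ is a selector on $S$.
\item Let $U$ be flat on $S$, and of order $N$. If $D=\{d_1,\dots,d_N\}$ has $N$ elements and $DS$ is exact, then $\diag(u_{d_1},\dots,u_{d_N})\,U$ is a selector on $DS$.
\item Let $R'$ be a selector on $S'$, and let $SS'$ be exact. If $R$ is a selector on $S$ of the same order as $R'$, then $RR'$ is a selector on $SS'$. If $U$ is flat on $S$ and of the same order as $R'$, then $UR'$ is flat on $SS'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear, and in (b) and (c) the orthogonality relations follow by multiplication. In (b), the coefficient of $u_{d_ig}$ has entries $\pm1$ in row $i$ and is zero elsewhere. In (c), the coefficient of $u_{gg'}$ is $\pm R_gR'_{g'}$ or $\pm U_gR'_{g'}$, where $U_g$ is the coefficient of $u_g$ in $U$. Each of its columns is, up to sign, a column of $R_g$ or of $U_g$.
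\end{proof}

The resulting rule for products is essentially the one of Suehiro and Hatori \cite{SuHa88}.

\begin{lemma}\label{ProductLemma}
Let $n\geq1$, and suppose that $\tau(L_i)\leq n$ for $i=1,\dots,s$. Then $\tau(2^eL_1\cdots L_s)\leq n$ for all integers $e\geq n(s-1)$.
\end{lemma}

\begin{proof}
Put $N=2^n$, and let $U(z)$ and $U'(z)$ be flat matrices of order $N$ and of lengths $a$ and $b$. By Lemma~\ref{SelectorLemma},
\[
U(z)\diag(1,z^a,\dots,z^{(N-1)a})\,U'(z^{Na})
\]
is flat of length $Nab$. Also, the direct sum $R$ of $N/2$ copies of $\diag(1,z^a)H_2$ is a selector on $\{1,z^a\}$, so $U(z)R$ is flat of length $2a$. Apply the first construction $s-1$ times, and the second $e-n(s-1)$ times.
\end{proof}

The rule for sums combines the concatenation of Tseng and Liu \cite{TsLi72} with the doubling and plug-in steps familiar from signed groups \cite{Crai95}.

\begin{lemma}\label{SumLemma}
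Let $a_1,\dots,a_r$ be non-negative integers with sum $L>0$, and suppose that $\tau(a_i)\leq n$ whenever $a_i>0$. Then $\tau(L)\leq2r(n+1)$. If $r$ is a power of $2$, then $\tau(L)\leq r(n+1)$.
\end{lemma}

\begin{proof}
We may add terms equal to $0$, and the case $r=1$ is trivial. So it suffices to prove the second assertion for $r=2^\rho\geq2$. Put $N=2^n$. For $a_i>0$, let $A_i$ be the Kronecker product of $r$ matrices of order $N$, of which the $i$th is flat of length $a_i$ and the others are identity matrices. For $a_i=0$, let $A_i=0$. Then $A_iA_i^*=A_i^*A_i=Na_iI$, and all of the matrices $A_i$ and $A_i^*$ commute with one another.

Let $[h_{ji}]$ be a Hadamard matrix of order $r$, and set
\[
X_j=\sum_{i=1}^rh_{ji}\,z^{a_1+\dots+a_{i-1}}A_i\qquad(j=1,\dots,r).
\]
Since the columns of $[h_{ji}]$ are orthogonal,
\begin{equation}\label{XSumEqn}
\sum_{j=1}^rX_jX_j^*=r\sum_{i=1}^rA_iA_i^*=rNL\,I.
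\end{equation}
For any matrix $X$, write $X^\dagger=z^{L-1}X^*$. Only the powers $1,z,\dots,z^{L-1}$ occur in $X_j$ and $X_j^\dagger$, and the coefficient of each of them has the form
\begin{equation}\label{LineForm}
I\otimes\dots\otimes I\otimes B\otimes I\otimes\dots\otimes I,
\end{equation}
where $B$ is a $(\pm1)$-matrix of order $N$.

Define block matrices by $M_1=X_1$ and
\[
M_j=\begin{pmatrix}M_{j-1}&I\otimes X_j\\-I\otimes X_j^\dagger&M_{j-1}^\dagger\end{pmatrix}
\qquad(j=2,\dots,r).
\]
All of the blocks $X_i$ and $X_i^*$ commute, so it follows by induction that
\[
M_jM_j^*=M_j^*M_j=I\otimes(X_1X_1^*+\dots+X_jX_j^*).
\]
By (\ref{XSumEqn}), the matrix $M=M_r$, which has order $K=2^{r-1}N^r$, satisfies $MM^*=rNL\,I$.

Index the block rows and block columns of $M$ by $\F_2^{r-1}$, with standard basis $e_1,\dots,e_{r-1}$. The block in position $(v,v')$ is one of the $\pm X_j$ or $\pm X_j^\dagger$ if $v+v'\in\{0,e_1,\dots,e_{r-1}\}$, and it is zero otherwise. Let $\sigma:\F_2^{r-1}\to\F_2^\rho$ be a linear map which sends $e_1,\dots,e_{r-1}$ to the $r-1$ non-zero vectors. Index the columns of $M$ by the elements $(v',y_1,\dots,y_r)$ of $\F_2^{r-1}\times\Z_N^r$, and give such a column the colour
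\[
(\sigma(v'),\ y_1+\dots+y_r)\in\F_2^\rho\times\Z_N.
\]
Each colour is given to $\kappa=K/(rN)$ columns, and $\kappa$ is a power of $2$.

Fix a row of $M$ and an exponent $m$ with $0\leq m<L$. The row meets $r$ non-zero blocks, one for each value of $\sigma(v')$. By (\ref{LineForm}), within each of these blocks $z^m$ occurs in $N$ columns, one for each value of $y_1+\dots+y_r$. Hence $z^m$ occurs in this row exactly once in each colour class, with coefficient $\pm1$.

Let $C$ be the matrix of order $K$ which is a Hadamard matrix of order $\kappa$ on each colour class and is zero between different classes. Then every entry of $MC$ has the form $\sum_{m=0}^{L-1}\pm z^m$, and $(MC)(MC)^*=\kappa rNL\,I=KL\,I$. So $MC$ is flat of length $L$, and $\tau(L)\leq r-1+rn$.
\end{proof}

Writing $L$ as a sum of ones, we see that $T(x)$ is finite. To start the recursion we need a better bound than this. We use the greedy argument given in \cite{Youn26}.

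\begin{lemma}\label{GreedyLemma}
$T(x)=o(\log x)$ as $x\to\infty$.
\end{lemma}

\begin{proof}
Put $n_0=T(3)$. By Lemma~\ref{ProductLemma}, every number $a=2^e(2^{n_0}3)^s$, with $e,s\geq0$, has $\tau(a)\leq n_0$. Fix $\eta\in(0,1)$. Since $\log_23$ is irrational, finitely many of its non-negative multiples suffice to meet every arc of length $-\log_2(1-\eta)$ modulo $1$. So there is an $x_0$ such that, for all $x\geq x_0$, the interval $[(1-\eta)x,x]$ contains one of the numbers $a$.

Starting from $L$, subtract such numbers until the remainder is less than $x_0$, and write what is left as a sum of ones. Each subtraction multiplies the remainder by at most $\eta$. So, by Lemma~\ref{SumLemma},
\[
\tau(L)\leq2(n_0+1)\Bigl(\frac{\log L}{\log(1/\eta)}+1+x_0\Bigr).
\]
As $\eta$ is arbitrary, the lemma follows.
\end{proof}

The one deep result that we use is the solution of Waring's problem in smooth numbers by Drappeau and Shao \cite{DrSh16}, which builds on the work of Harper \cite{Harp16}. They show that every sufficiently large integer $Y$ is a sum of a bounded number of squares of integers whose prime factors are at most a fixed power of $\log Y$. In particular, the following holds.

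\begin{lemma}\label{SmoothLemma}
There are absolute constants $s_0\geq1$ and $c_5\geq1$ such that every sufficiently large integer $Y$ is a sum of at most $s_0$ positive integers, none of which has a prime factor greater than $(\log Y)^{c_5}$.
\end{lemma}

We can now prove Lemma~\ref{RecursionLemma}. Let $L$ be a large integer, and put
\[
P=(\log L)^{c_5},\qquad n=T(P),\qquad n_1=2s_0(n+1),\qquad n_2=2(n_1+1).
\]
By Lemma~\ref{GreedyLemma}, we have $n\leq\frac1{16}\log_2P$ and $n_2=o(\log\log L)$. We claim that, for integers $Y$ and $e$,
\begin{equation}\label{EvenEqn}
\tau(2^eY)\leq n_1\qquad\mbox{whenever $1\leq Y\leq L$ and $e\geq\tfrac18\log_2Y$.}
\end{equation}
Indeed, $Y$ is a sum of at most $s_0$ positive integers $Y'$ with no prime factor greater than $P$. This is trivial if $Y\leq P$, and otherwise it follows from Lemma~\ref{SmoothLemma}. Write $Y'=L_1\cdots L_s$, where each $L_i\leq P$ and $s\geq1$ is as small as possible. The product of any two of the factors exceeds $P$, so $Y\geq P^{(s-1)/2}$. Hence
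\[
n(s-1)\leq\tfrac1{16}\log_2P\cdot\frac{2\log_2Y}{\log_2P}\leq e.
\]
Lemma~\ref{ProductLemma} now gives $\tau(2^eY')\leq n$, and Lemma~\ref{SumLemma} gives (\ref{EvenEqn}).

Thus we can handle every length which is divisible by a large enough power of $2$. We remove almost all of the low binary digits of $L$ with one further summand, which is a product of only $O(\log\log L)$ odd factors and a small power of $2$.

Let $r$ be the least integer such that $2^r\geq\frac18\log_2L$, and put $f=rn_2$. Then $2^{r+1}<\frac12\log_2L$, and $f=o((\log\log L)^2)$. So $2^{f+1}\leq Q(L)$. Write
\[
L=L_0+2^fu,\qquad\mbox{where $0\leq L_0<2^{f+1}$ and $u$ is odd.}
\]
We choose odd numbers $F_0,\dots,F_{r-1}$ in turn, so that
\begin{equation}\label{AdicEqn}
u\equiv F_0F_1\cdots F_{i-1}\pmod{2^{2^i}}\qquad(i=0,1,\dots,r).
\end{equation}
For $i=0$, this says that $u$ is odd. If it holds for some $i<r$, let $F_i$ be the least positive residue of $u(F_0\cdots F_{i-1})^{-1}$ modulo $2^{2^{i+1}}$. Then (\ref{AdicEqn}) holds for $i+1$, and
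\[
F_i=1+2^{2^i}Y_i,\qquad\mbox{where $0\leq Y_i<2^{2^i}$.}
\]
By (\ref{EvenEqn}) and Lemma~\ref{SumLemma}, we have $\tau(F_i)\leq n_2$. So, by Lemma~\ref{ProductLemma}, the product $F=F_0\cdots F_{r-1}$ satisfies
\[
\tau(2^fF)\leq n_2.
\]
Moreover, $F<2^{2^{r+1}}<\sqrt L<u$, the last inequality holding because $2^f=L^{o(1)}$. By (\ref{AdicEqn}), the number $Y=(u-F)/2^{2^r}$ is therefore a positive integer, and
\[
L=L_0+2^fF+2^{f+2^r}Y.
\]
Since $Y\leq L$ and $2^r\geq\frac18\log_2L$, the bound (\ref{EvenEqn}) applies to the last term. Using Lemma~\ref{SumLemma} with four terms, one of them $0$, we obtain
\[
\tau(L)\leq4\bigl(\max\{T(Q(L)),n_2\}+1\bigr).
\]
Finally, $P\leq Q(L)$, so $n_2$ is at most an absolute constant times $T(Q(L))$. Hence $\tau(L)=O(T(Q(L)))$ for all large $L$. The functions $T$ and $Q$ are non-decreasing for large arguments, and $T\geq1$, so Lemma~\ref{RecursionLemma} follows.

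\section{Proof of Theorem 1.2}\label{GroupSection}

Whenever we form a direct product of $G$ with an elementary abelian $2$-group, we extend $\psi$ to it through the projection onto $G$. By Lemma~\ref{SelectorLemma}(c), a Sylvester matrix of order $2^n$ times a selector on $S$ of order $2^n$ is flat on $S$. So Lemma~\ref{LiftLemma} reduces the theorem to the construction of selectors:
\begin{equation}\label{Reduction}
\parbox{0.8\textwidth}{\it If there is a selector of order $2^n$ on the whole of $G\times\Z_2^d$, then the conclusion of Theorem~\ref{GroupThm} holds for all $t\geq d+4n$.}
\end{equation}

We begin with case (i). Let $G=G_0\trianglerighteq G_1\trianglerighteq\dots\trianglerighteq G_r=1$, where $G_{i-1}/G_i$ is cyclic of order $m_i$ and is generated by the image of $x_i$. Put $S_i=\{1,x_i,\dots,x_i^{m_i-1}\}$. Each element of $G$ is uniquely a product $g_1\cdots g_r$ with $g_i\in S_i$. Let $n=T(\max m_i)$, and let $V_1,\dots,V_r$ be copies of $\Z_2^n$.

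Take a flat matrix of length $m_i$ and order $2^n$, and replace $z$ by $u_{x_i}$. Since $u_{x_i}^j=\pm u_{x_i^j}$, the result is flat on $S_i$. Lemma~\ref{SelectorLemma}(b), with $D=V_i$, turns it into a selector on $S_i\times V_i$. By Lemma~\ref{SelectorLemma}(c), the product of these $r$ selectors is
\begin{equation}\label{SeriesSelector}
\mbox{a selector of order $2^n$ on $G\times\Z_2^{rn}$.}
\end{equation}
By (\ref{Reduction}), we may take any $t\geq(r+4)n$. Since $n\leq T(|G|)\leq c_3^{\log^*|G|}$, this proves case (i).

For case (ii), we make one selector from each Sylow subgroup and take a direct sum. Put $k=|G|$. For each prime $p$ dividing $k$, let $G_p$ be a Sylow $p$-subgroup, of order $p^{a_p}$ and index $m_p$. By Lemma~\ref{GreedyLemma}, $T(x)=O(\log x)$ for $x\geq2$. So there is an integer $j=O(\log k)$ such that $j\geq T(k)$, and $j\geq a_pT(p)$ for all of these primes $p$.

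Apply (\ref{SeriesSelector}) to a composition series of $G_p$. This gives a selector of order $2^{T(p)}$ on $G_p\times\Z_2^{a_pT(p)}$. We can adjoin a further factor $\langle v\rangle\cong\Z_2$ to the group by multiplying by a direct sum of copies of $\diag(1,u_v)H_2$. Doing this as often as necessary, and then taking a direct sum of copies of the result, we obtain a selector $R_p'$ of order $2^jm_p$ on $G_p\times\Z_2^j$.

Next, since $j\geq T(m_p)$, there is a flat matrix of length $m_p$ and order $2^j$. Replacing $z$ by the cyclic shift matrix of order $m_p$ gives a Hadamard matrix of order $2^jm_p$. Let $D_p$ be a set of representatives for the left cosets of $G_p$ in $G$, and introduce a second copy of $\Z_2^j$. By Lemma~\ref{SelectorLemma}(b), this Hadamard matrix yields a selector $R_p$ of order $2^jm_p$ on $D_p\times\Z_2^j$. The product $D_pG_p=G$ is exact. Therefore $R_pR_p'$ is a selector of order $2^jm_p$ on $G\times\Z_2^{2j}$, and this group does not depend on $p$.

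The indices $m_p$ are at most $k$, and their greatest common divisor is $1$. If $m$ is one of them, then every residue class modulo $m$ contains a sum of fewer than $m$ of them, with repetitions allowed. So every integer which is at least $k^2$ is a non-negative integer combination of the $m_p$. In particular, this is true of the power $2^e$ with $k^2\leq2^e<2k^2$. The corresponding direct sum of copies of the matrices $R_pR_p'$ is a selector of order $2^{j+e}$ on $G\times\Z_2^{2j}$. By (\ref{Reduction}), we may take any $t\geq6j+4e$, and this bound is $O(\log k)$.

\section{Proof of the Proposition}\label{PropositionSection}

We first record the group ring form of orthogonality, which is also used in the next section. Let $\psi$ be a cocycle on a finite group $G$, and put $X=\sum_gu_g\in\Z_\psi G$. Since $u_{gh}u_h^*=\psi(g,h)u_g$,
\[
XX^*=\sum_{g\in G}\Bigl(\sum_{h\in G}\psi(g,h)\Bigr)u_g.
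\]
By (\ref{CocycleEqn}), the inner product of rows $gh$ and $h$ of the matrix of $\psi$ is
\[
\sum_l\psi(gh,l)\psi(h,l)=\psi(g,h)\sum_l\psi(g,hl),
\]
which is, up to sign, the sum of row $g$. Hence
\begin{equation}\label{Criterion}
\mbox{$\psi$ is orthogonal if and only if $XX^*=|G|$.}
\end{equation}

Now let $\psi$ be as in the proposition. We use Turyn's self-conjugacy argument \cite{Tury65}. The group $\{\pm u_g\}$ is abelian. So it is the direct product of a cyclic group of order $k$ and a $2$-group $A$, where $A/\{\pm1\}\cong\Z_2^t$. The exponent of $A$ divides $4$. Choose a character of $\{\pm u_g\}$ which sends $-1$ to $-1$, and which sends a generator of the cyclic factor to a primitive $k$th root of unity $\zeta$. It extends to a ring homomorphism, which sends $X$ to
\[
\xi=\sum_{j=0}^{k-1}x_j\zeta^j,
\]
where each $x_j$ is a sum of $2^t$ fourth roots of unity. By (\ref{Criterion}), we have $\xi\bar\xi=2^tp^2$.

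The prime $p$ is inert in $\Q(i)$ and totally ramified in $\Q(\zeta)$. So only one prime ideal of $\Q(i,\zeta)$ lies above $p$, and it is fixed by complex conjugation. It follows that $p$ divides $\xi$ in the ring of integers $\Z[i,\zeta]$. The powers $\zeta^j$ with $0\leq j<p^2-p$ form a basis of this ring over $\Z[i]$. The coordinates of $\xi$ in this basis are the differences $x_j-x_{j'}$, where $p^2-p\leq j'<p^2$ and $j'\equiv j\pmod p$. As $\xi\neq0$, one of these differences is a non-zero multiple of $p$. Hence $p\leq2^{t+1}$, as required.

\section{Proof of Lemma 1.4}\label{LemmaSection}

The idea is to enlarge the flat matrix so that each of its generalized diagonals becomes a bent function of the Maiorana--McFarland type \cite{McFa73}. Its expansion in the matrices of an extraspecial group then has coefficients of constant absolute value.

Put $N=2^n$, $V=\F_2^n$ and $W=V\times V$. Let $U$ be the given matrix, with rows and columns indexed by $V$. Define a matrix $\widetilde U$, with rows and columns indexed by $W$, by
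\[
\widetilde U[(x,y),(x',y')]=(-1)^{x\cdot y+y\cdot y'}\,U[x,x'].
\]
This is the Kronecker product of $U$ with a Sylvester matrix, with some of its rows negated. So
\begin{equation}\label{TildeEqn}
\widetilde U\widetilde U^*=N^2|G|\,I.
\end{equation}

For $a,b\in W$, let $E_{a,b}$ be the signed permutation matrix whose entry in position $(w,w+a)$ is $(-1)^{b\cdot w}$, for each $w\in W$. Then
\[
E_{0,0}=I\qquad\mbox{and}\qquad E_{a,b}E_{a',b'}=(-1)^{a\cdot b'}E_{a+a',b+b'}.
\]
By Fourier inversion on each diagonal $\{(w,w+a):w\in W\}$, these $N^4$ matrices form a basis for the rational matrices of order $N^2$, and
\[
\widetilde U=\sum_{a,b\in W}c_{a,b}E_{a,b},\qquad\mbox{where}\quad
c_{a,b}=N^{-2}\sum_{w\in W}(-1)^{b\cdot w}\,\widetilde U[w,w+a].
\]
Write $a=(a_1,a_2)$ and $b=(b_1,b_2)$, and let $\mathbf1\in V$ be the all-ones vector. Since $y\cdot y=y\cdot\mathbf1$ in $\F_2$,
\[
c_{a,b}=N^{-2}\sum_{x\in V}(-1)^{b_1\cdot x}\,U[x,x+a_1]\sum_{y\in V}(-1)^{y\cdot(x+a_2+b_2+\mathbf1)}.
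\]
The inner sum is $N$ for $x=a_2+b_2+\mathbf1$, and it vanishes for all other $x$. So $Nc_{a,b}$ is, up to sign, a single entry of $U$, and therefore has the form $\sum_{g\in G}\pm u_g$.

Let $\Gamma=G\times W\times W\cong G\times\Z_2^{4n}$. We have shown that
\[
N\widetilde U=\sum_{\gamma\in\Gamma}\omega_\gamma,\qquad\mbox{where}\quad\omega_{(g,a,b)}=\pm u_gE_{a,b}.
\]
Replacing $U$ by $-U$ if necessary, we may assume that $\omega_1=I$. The matrices $\omega_\gamma$ are linearly independent over $\Z$, they satisfy $\omega_\gamma^*=\omega_\gamma^{-1}$, and
\[
\omega_\gamma\omega_\delta=\varphi(\gamma,\delta)\,\omega_{\gamma\delta}
\]
for some signs $\varphi(\gamma,\delta)$. By associativity, $\varphi$ is a cocycle on $\Gamma$, and the $\omega_\gamma$ span a copy of $\Z_\varphi\Gamma$. By (\ref{TildeEqn}), their sum $X$ satisfies
\[
XX^*=N^4|G|\,I=|\Gamma|\,I.
\]
So $\varphi$ is orthogonal, by (\ref{Criterion}). Since $\omega_{(g,0,0)}=\pm u_gI$, the restriction of $\varphi$ to $G$ is cohomologous to $\psi$.

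This proves the lemma for $t=4n$. For larger $t$, multiply $\varphi$ by the orthogonal cocycle $(v,v')\mapsto(-1)^{v\cdot v'}$ on $\Z_2^{t-4n}$. The matrix of the product is the Kronecker product of two Hadamard matrices, and the restriction to $G$ is unchanged.

\end{document}
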